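# The Liouville metric in every dimension: uniqueness, convergence and simultaneous conformal covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $d\ge2$ the metric obtained by exponentiating the log-correlated Gaussian field is unique up to a constant factor. Combined with known tightness results, this shows that Liouville first passage percolation on $\mathbb R^d$ converges throughout the subcritical phase. Both statements were open for $d\ge3$. We also prove that the limit is given by a deterministic local rule which commutes with all conformal maps and all Weyl scalings simultaneously.

## 1. Introduction

### 1.1 Previous results

A quantum surface should carry a canonical geometry that does not depend on coordinates. Sheffield and Wang [SW] established this for the area measure, which almost surely commutes with all conformal maps simultaneously. Gaussian multiplicative chaos defines volume in every dimension, but a canonical *distance* has been available only in the plane.

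* **Dimension two.** Ding, Dubédat, Dunlap and Falconet [DDDF] proved tightness of the approximating metrics. Gwynne and Miller [GM1] proved uniqueness of the limit in the subcritical phase, and Ding and Gwynne [DG1] proved it in all phases. In the subcritical phase, covariance under one fixed conformal map was proved in [GM3]. Devlin [Dev] proved it for all maps simultaneously, again in the subcritical phase.
* **Dimension $d\ge3$.** Constructing the metric is Problem 7.19 of [GM1]. Ding, Gwynne and Zhuang [DGZ] proved tightness. Contreras Hip and Zhuang [CZ] showed that subsequential limits satisfy natural axioms. Both papers conjecture uniqueness of the limit and leave it open.

We prove this conjecture, and then the analogue of the Sheffield–Wang theorem for the resulting metric.

### 1.2 Definitions

Fix $d\ge2$. Let $h$ be the log-correlated Gaussian field (LGF) on $\mathbb R^d$. For test functions of integral zero,
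$$\operatorname{Cov}\big((h,\rho_1),(h,\rho_2)\big)=\iint\rho_1(u)\rho_2(v)\log\frac1{|u-v|}\,du\,dv .$$
Write $h_r(x)$ for its average on $\partial B(x,r)$, and normalise by $h_1(0)=0$. Modulo constants, the law of $h$ is invariant under similarities. An *admissible field* is an LGF plus a random continuous function, which may depend on the LGF.

A metric on a domain is *continuous* if it induces the Euclidean topology. The internal distance $D(u,v;U)$ is the infimum of the $D$-lengths of paths from $u$ to $v$ in $U$. For continuous $f$, let $e^{\xi f}\cdot D$ be the length metric obtained by integrating $e^{\xi f}$ against $D$-length.

Following [CZ], a **weak metric** with parameters $\xi,Q>0$ is a measurable map $g\mapsto D_g$ from distributions to continuous metrics on $\mathbb R^d$ with the following properties. In I–IV, $g$ is any admissible field.

* **I. Length.** Almost surely $D_g$ is a length metric.
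* **II. Locality.** For each open $U$, $D_g(\cdot,\cdot;U)$ is a.s. determined by $g|_U$.
* **III. Weyl scaling.** Almost surely $D_{g+f}=e^{\xi f}\cdot D_g$ for all continuous $f$.
* **IV. Translation.** For each $x$, a.s. $D_{g(\cdot+x)}=D_g(\cdot+x,\cdot+x)$.
* **V. Tightness.** The metrics $r^{-\xi Q}e^{-\xi h_r(0)}D_h(r\cdot,r\cdot)$, $r>0$, are tight for local uniform convergence, and every subsequential limit is a continuous metric.

Next we define Liouville first passage percolation. Let $\mathfrak K\ge0$ be smooth, radial and compactly supported, with $\int\mathfrak K^2=1$. Define $\mathsf K$ by $\widehat{\mathsf K}(\zeta)=(\int_{|\zeta'|>|\zeta|}|\widehat{\mathfrak K}(\zeta')|^2d\zeta')^{1/2}$, and put $\mathsf K_\varepsilon=\varepsilon^{-d}\mathsf K(\cdot/\varepsilon)$. Convolution with $\mathsf K_\varepsilon$ reproduces the white-noise cutoff in law [CZ]. Set
$$D^\varepsilon_g(z,w)=\inf_{P:z\to w}\int_0^1e^{\xi (g*\mathsf K_\varepsilon)(P(t))}|P'(t)|\,dt,\qquad \mathsf a_\varepsilon=\operatorname{median}D_h^\varepsilon(0,e_1).$$
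Let $Q(\xi)$ be the distance exponent of [DGZ, Proposition 1.1]. The *subcritical phase* is $Q(\xi)>\sqrt{2d}$.

**Theorem A** ([DGZ, Theorem 1.2]; [CZ, Theorems 1.3 and 1.6]). *Let $\xi$ be subcritical. For every sequence $\varepsilon\to0$ there are a subsequence and a weak metric $D$ with parameters $\xi,Q(\xi)$ such that, along the subsequence, $\mathsf a_\varepsilon^{-1}D^\varepsilon_g\to D_g$ locally uniformly in probability whenever $g$ is an LGF plus a bounded continuous function.*

### 1.3 New results

**Theorem 1 (uniqueness).** *Let $d\ge2$, and let $D,\tilde D$ be weak metrics with the same parameters. There is a deterministic $c>0$ such that a.s. $\tilde D_g=cD_g$ for each admissible field $g$.*

**Theorem 2 (convergence).** *Let $d\ge2$ and let $\xi$ be subcritical. There is a weak metric $D$ such that $\mathsf a_\varepsilon^{-1}D^\varepsilon_g\to D_g$ locally uniformly in probability as $\varepsilon\to0$, whenever $g$ is an LGF plus a bounded continuous function.*

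A map $\phi:V\to U$ between domains is *conformal* if it is smooth and injective and its derivative is everywhere a positive multiple $|\phi'|$ of an orthogonal matrix. It need not be onto. Write
$$g^\phi=g\circ\phi+Q\log|\phi'|,\qquad \phi^*D=D(\phi(\cdot),\phi(\cdot);\phi(V)).$$

**Theorem 3 (all conformal maps simultaneously).** *Let $D$ be a weak metric. There is a deterministic class $\mathcal C$ of pairs $(U,g)$, where $g$ is a distribution on a domain $U\subset\mathbb R^d$, and a deterministic rule assigning to each pair a continuous length metric $\mathbf D_{U,g}$ on $U$, such that:*

1. *Almost surely $(\mathbb R^d,h)\in\mathcal C$ and $\mathbf D_{\mathbb R^d,h}=D_h$.*
2. *If $(U,g)\in\mathcal C$ and $f$ is continuous on $U$, then $(U,g+f)\in\mathcal C$ and $\mathbf D_{U,g+f}=e^{\xi f}\cdot\mathbf D_{U,g}$.*
3. *If $(U,g)\in\mathcal C$ and $\phi:V\to U$ is conformal, then $(V,g^\phi)\in\mathcal C$ and $\mathbf D_{V,g^\phi}=\phi^*\mathbf D_{U,g}$.*

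Parts 2 and 3 have no exceptional sets. Taking $\phi$ to be an inclusion gives locality for all domains at once.

Theorem 3 contains the ordinary coordinate change formula. Indeed, for a fixed Möbius map $\phi$, the field $h\circ\phi$ is again an LGF plus a constant away from the pole, so part 1 applies to it as well. For $d\ge3$ this formula is new even for a single dilation.

For $d=2$, Theorem 3 also applies to the critical metric, which is a weak metric with $Q=2$ by [DG1, §1.3] and [DG2]. That case is not covered by [Dev]. We do not treat the discontinuous supercritical metrics.

Theorem A is used only in the proof of Theorem 2.

### 1.4 Method

As in [GM1, DG1], we take the optimal constants in $c_*D_h\le\tilde D_h\le C_*D_h$ and suppose that $c_*<C_*$. We then find small "shortcuts" and subtract bump functions from the field to pull a geodesic through them. Comparing the original and shifted fields by counting is the idea of [DG1]. A related summation of local deficits is used for Dirichlet forms in [ABK].

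Our main new step is to weight each possible shift by the fraction of time the geodesic spends near it. A single first-moment estimate then gives, for $R=\tilde D_h(z,w)/D_h(z,w)$,
$$\mathbb P[R>C_*-\delta]\le \mathrm{const}\cdot\delta\;\mathbb P[R>C_*-\delta].$$
For small $\delta$ this contradicts the optimality of $C_*$. The argument needs no planar topology, Markov property, confluence of geodesics or moment bounds for distances.

For Theorem 3 we use, as in [SW, GM3, Dev], that conformal maps are nearly similarities at small scales. We combine this with Lusin's theorem to characterise the metric pathwise.

**Conventions.** We write $B_r=B(0,r)$. Geodesics are parametrised by length. All $\sigma$-algebras are completed. Events that quantify over paths are built from analytic sets, so they are universally measurable, jointly with their parameters.

## 2. Frames and independence across scales

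Put
$$A=\{1/2<|u|<7\},\qquad A'=\{1\le|u|\le5\}.$$
A **frame** is a similarity $\sigma(u)=x+rOu$ with $O$ orthogonal. Its *depth* $t$ is defined by $r=100^{-t}$, and its *core* is $\sigma(B_{1/4})$. For $n\in\mathbb N$, define a measure on frames by
$$m_n(d\sigma)=\frac{\mathbf 1_{[n,2n]}(t)\,dt}{n}\,\frac{dx}{|B_{r/4}|}\,dO,$$
where $dO$ is Haar probability measure. Its restriction $\nu_{y,n}$ to the frames whose core contains $y$ is a probability measure.

A measurable set $\mathcal G$ of frames has **density at least $\alpha$** in a domain $U$ if, for every compact $K\subset U$,
$$\liminf_{n\to\infty}\ \inf_{y\in K}\nu_{y,n}(\mathcal G)\ge\alpha .$$
It is **abundant** in $U$ if this holds with $\alpha=1/4$ and $\limsup$ in place of $\liminf$.

Let $\mathcal F_\sigma$ be generated by the variables $(h,\rho)$ with $\rho\in C_c^\infty(\sigma(A))$ and $\int\rho=0$. For test functions of integral zero, $\operatorname{Var}(h,\rho)=c_d\int|\hat\rho|^2|\zeta|^{-d}d\zeta$. We use two Gaussian facts.

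**Cameron–Martin formula.** For $f\in C_c^\infty$, let $\|f\|^2=c_d^{-1}\int|\hat f|^2|\zeta|^dd\zeta$. Let $\langle h,f\rangle$ be the associated centred Gaussian variable, of variance $\|f\|^2$. If $Y\ge0$ is a function of the field modulo constants, then $\mathbb EY(h)=\mathbb E[Y(h-f)e^{\langle h,f\rangle-\|f\|^2/2}]$. Hence
$$\mathbb E\big[Y(h-f)\mathbf 1\{\langle h,f\rangle\ge-T\}\big]\le e^{T+\|f\|^2/2}\,\mathbb EY(h).\tag{2.1}$$
The function $f_\sigma=f\circ\sigma^{-1}$ has $\|f_\sigma\|=\|f\|$. We fix versions of $\langle h,f_\sigma\rangle$ that are jointly measurable in $\sigma$ and $h$.

**Gaussian Hölder inequality** [CDP, Theorem 1]. Let $H_1,\dots,H_k$ be linear spaces of jointly Gaussian centred variables, and let $p\ge1$. Suppose $\operatorname{Var}\sum X_i\le p\sum\operatorname{Var}X_i$ whenever $X_i\in H_i$. Then, for events $E_i$ determined by $H_i$,
$$\mathbb P\Big[\bigcap E_i\Big]\le\prod\mathbb P[E_i]^{1/p}.\tag{2.2}$$
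This is stated in [CDP] in finite dimensions, and extends by approximating the $E_i$ by cylinder events.

**Lemma 2.1.** *Let $\rho_1,\rho_2$ be test functions of integral zero, supported in $\{R\le|u-y|\le\Lambda R\}$ and $B(y,\alpha R)$ respectively, with $\alpha\le1/2$. The correlation of $(h,\rho_1)$ and $(h,\rho_2)$ is at most $C(d,\Lambda)\alpha$ in absolute value.*

*Proof.* We may take $y=0$ and $R=1$. Write $\rho_2=\alpha^{-d}\rho(\cdot/\alpha)$, so that $(h,\rho)$ and $(h,\rho_2)$ have the same variance. Choose smooth compactly supported cutoffs $\chi_1,\chi_2$, equal to 1 on $\{1\le|u|\le\Lambda\}$ and $B_1$, and supported in $\{|u|>0.9\}$ and $B_{1.1}$, respectively. Since $\int\rho=0$, the covariance equals $\iint\rho_1(u)\rho(v)G(u,v)\,du\,dv$, where
$$G(u,v)=\chi_1(u)\chi_2(v)\big(\log|u|-\log|u-\alpha v|\big).$$
The function $G$ and each of its derivatives are $O(\alpha)$. By Plancherel and Cauchy–Schwarz, the absolute correlation is at most $C(\iint|\hat G(\zeta,\zeta')|^2|\zeta|^d|\zeta'|^d)^{1/2}=O(\alpha)$. ∎

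**Lemma 2.2.** *There is $p_0=p_0(d)\in(0,1)$ such that, in each of the following cases, the set $\{\sigma:E_\sigma\text{ does not occur}\}$ a.s. has density at least $7/8$ in $\mathbb R^d$.*

*(a) $(E_\sigma)$ is a jointly measurable family with $E_\sigma\in\mathcal F_\sigma$ and $\mathbb P[E_\sigma]\le p_0$.*

*(b) $E_\sigma=\{\min_{f\in\Phi}\langle h,f_\sigma\rangle<-T\}$, where $\Phi\subset C_c^\infty$ is finite and $T=T(\Phi)$ is large enough.*

*Proof.* Choose $\lambda$ with $2e^{-\lambda/8}100^{3d}\le1/2$. Call $\sigma_1,\dots,\sigma_k$ a *chain* if their cores have a common point $y$ and each depth exceeds the previous one by at least 1. We first show that every chain satisfies
$$\mathbb P\Big[\bigcap_{i=1}^kE_{\sigma_i}\Big]\le e^{-\lambda k}.\tag{2.3}$$

In case (a), $\sigma_i(A)\subset\{r_i/4<|u-y|<8r_i\}$. By Lemma 2.1, the correlations between the Gaussian spaces generating $\mathcal F_{\sigma_i}$ and $\mathcal F_{\sigma_j}$ are at most $C100^{-|i-j|}$. So (2.2) applies with some $p=p(d)$, and we take $p_0=e^{-\lambda p}$.

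In case (b), let $f,f'\in\Phi$ and $i\le j$. The absolute covariance of $\langle h,f_{\sigma_i}\rangle$ and $\langle h,f'_{\sigma_j}\rangle$ is at most
$$c_d^{-1}\|f'_{\sigma_j}\|_{L^1}\int|\widehat{f_{\sigma_i}}|\,|\zeta|^d\,d\zeta\le C(r_j/r_i)^d.$$
A sum of one such variable from each frame therefore has variance at most $C'k$. So the left side of (2.3) is at most $|\Phi|^ke^{-T^2k/(2C')}$, which suffices for large $T$.

Now let $W_{y,n}=\nu_{y,n}\{\sigma:E_\sigma\text{ occurs}\}$. This is the average, over $t\in[0,1]$, $v\in B_{1/4}$ and $O$, of $\frac1n\sum_{i=n}^{2n-1}\mathbf 1_{E_{\sigma_i}}$, where $\sigma_i(u)=y+100^{-i-t}(v+Ou)$. Every subfamily of these frames is a chain. Jensen's inequality and (2.3) give
$$\mathbb Ee^{\lambda nW_{y,n}}\le\sup_{t,v,O}\mathbb E\prod_i\big(1+e^\lambda\mathbf 1_{E_{\sigma_i}}\big)\le2^n .$$
Thus $\mathbb P[W_{y,n}>1/8]\le2^{-n}100^{-3dn}$. By Borel–Cantelli, a.s. for all large $n$ we have $W_{y,n}\le1/8$ for every $y\in B_n\cap100^{-3n}\mathbb Z^d$. Finally, the total variation distance between $\nu_{y,n}$ and $\nu_{y',n}$ is at most $C100^{2n}|y-y'|$, which handles the remaining points $y$. ∎

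## 3. Deterministic comparison of length metrics

In this section $D,\tilde D$ are deterministic continuous length metrics on a domain $U$. We consider only frames with $\sigma(\overline B_7)\subset U$.

A *gauge* is a nondecreasing function $\beta:(0,1/8]\to(0,1/8]$ with $\beta(\varepsilon)\le\varepsilon$. We say that $D$ is **$\beta$-regular in $\sigma$ with unit $a>0$** if $D^\sigma=a^{-1}D(\sigma\cdot,\sigma\cdot)$ satisfies the following for all $\varepsilon\in(0,1/8]$.

* **(R1)** If $u\in A'$ and $|u-v|\ge\varepsilon$, then $D^\sigma(u,v)\ge\beta(\varepsilon)$.
* **(R2)** If $u,v\in A'$ and $|u-v|\le\beta(\varepsilon)$, then $D^\sigma(u,v;A)<\varepsilon$.

These conditions depend only on the $D^\sigma$-lengths of paths in $A$. For (R1), stop a path when it leaves $B(u,\varepsilon)$.

By (R2) and connectedness, the $D^\sigma$-diameter of $A'$ is at most a constant $L=L(\beta,d)$. Put $s_\beta=\beta(\beta(1/8))$. Combining (R1) and (R2) gives
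$$D^\sigma(u,v)=D^\sigma(u,v;B(u,1/8))\qquad\text{for }u,v\in A',\ |u-v|\le s_\beta.\tag{3.1}$$

A **$(c,s)$-shortcut** in $\sigma$ is a path $\gamma$ in $A'$, with endpoints $u,v$, such that
$$|u-v|=\operatorname{diam}\gamma=s,\qquad \operatorname{len}(\sigma\circ\gamma;\tilde D)\le c\,D(\sigma u,\sigma v).$$
Diameters are Euclidean unless another metric is named.

### Three estimates along a geodesic

Let $P$ be a $D$-geodesic from $z$ to $w\neq z$. If $z,w\notin\sigma(B_7)$, let $\ell_P(\sigma)$ be the time that $P$ spends in the core of $\sigma$. Otherwise put $\ell_P(\sigma)=0$.

The time spent within Euclidean distance $8\cdot100^{-n}$ of $\{z,w\}$ tends to zero. So Fubini's theorem gives
$$\int_{\mathcal G}\ell_P\,dm_n\ge\big(D(z,w)-o(1)\big)\inf_{y\in P}\nu_{y,n}(\mathcal G).\tag{3.2}$$

If $D$ is $\beta$-regular in $\sigma$ with unit $a$, then
$$\ell_P(\sigma)\le La.\tag{3.3}$$
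Indeed, all visits to the core lie between the first and last visits to $\sigma(\partial B_1)$, and these two points are at distance at most $La$.

Suppose next that $\Delta=\lambda D-\tilde\lambda\tilde D$ is nonnegative, where $\lambda,\tilde\lambda>0$. Define the *local deficit*
$$\Delta_P(\sigma)=\sup\{\Delta(P(\tau),P(\tau')):P([\tau,\tau'])\subset\sigma(B_7)\},\qquad\sup\emptyset=0 .$$
Then, with $N=14^d/|B_{1/4}|$,
$$\int\Delta_P\,dm_n\le N\Delta(z,w).\tag{3.4}$$
To see this, note that $D$ is additive along $P$ and $\tilde D$ is subadditive. Since $\Delta\ge0$, the deficits of disjoint segments of $P$ sum to at most $\Delta(z,w)$. For fixed $r$, the balls $\sigma(B_7)$ with centres in $x+14r\mathbb Z^d$ are disjoint, so their local deficits sum to at most $\Delta(z,w)$. Integrating over $x\in[0,14r)^d$, $t$ and $O$ gives (3.4).

**Lemma 3.1.** *Let $\mathcal G$ be abundant in $U$. Suppose that in each $\sigma\in\mathcal G$ both $D$ and $\tilde D$ are $\beta$-regular with a common unit, which may depend on $\sigma$.*

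*(a) We have $C^{-1}D\le\tilde D\le CD$, where $C=L/\beta(1/8)$.*

*(b) If no $\sigma\in\mathcal G$ has a $(c,s_\beta)$-shortcut, then $\tilde D\ge cD$.*

*Proof.* (a) We follow the chaining idea of [GM2]. Let $P$ be a path of finite $D$-length from $z$ to $w$, parametrised by length. There are arbitrarily large $n$ such that every point of $P$ lies in the core of a frame of $\mathcal G$ with depth in $[n,2n]$.

Put $\tau_0=0$. Given $\tau_i$, choose such a frame $\sigma_i$ for the point $P(\tau_i)$, with unit $a_i$. Let $\tau_{i+1}$ be the next exit time from $\sigma_i(B_2)$. By uniform continuity of $P$, the process stops at a ball that $P$ does not leave again. For every earlier index, (R1) gives $\tau_{i+1}-\tau_i\ge\beta(1/8)a_i$. The sphere $\sigma_i(\partial B_2)$ therefore has $\tilde D$-diameter at most $C(\tau_{i+1}-\tau_i)$.

The balls that are maximal under inclusion cover the connected set $P$. Among them there is a sequence of distinct balls leading from $z$ to $w$ in which consecutive balls intersect. Consecutive balls are not nested, so their boundary spheres intersect. Hence
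$$\tilde D(z,w)\le C\operatorname{len}(P;D)+3\max_i\operatorname{diam}_{\tilde D}\sigma_i(\overline B_2).$$
The last term tends to zero as $n\to\infty$. Take the infimum over $P$, and then exchange the two metrics.

(b) Let $c_0=\inf\tilde D/D$, which is positive by (a). Suppose $c_0<c$, and put $\Delta=\tilde D-c_0D\ge0$. Let $P$ be a $\tilde D$-geodesic from $z$ to $w$. We apply (3.2)–(3.4) with the roles of the metrics exchanged.

Let $\sigma\in\mathcal G$ have unit $a$ and $\ell_P(\sigma)>0$. Then $\sigma^{-1}\circ P$ contains a crossing of $A'$. A minimal subpath of this crossing with diameter at least $s_\beta$ has diameter exactly $s_\beta$, attained by its endpoints $u,v$. This subpath is not a shortcut, so $\tilde D(\sigma u,\sigma v)>cD(\sigma u,\sigma v)$. By (R1) and (3.3),
$$\Delta_P(\sigma)\ge(1-c_0/c)\,\beta(s_\beta)\,a\ge(1-c_0/c)\,\beta(s_\beta)\,\ell_P(\sigma)/L .$$
Integrate over $\mathcal G$ and let $n\to\infty$ along a sequence given by abundance. We obtain
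$$\Delta(z,w)\ge\alpha\tilde D(z,w),\qquad\alpha=\frac{(1-c_0/c)\beta(s_\beta)}{4LN}\in(0,1).$$
In a locally compact length space, each point has a neighbourhood in which any two points are joined by a geodesic. So $(1-\alpha)\tilde D\ge c_0D$ holds locally. It then holds for lengths of paths, and hence globally. This contradicts the definition of $c_0$. ∎

## 4. Forcing a geodesic through a shortcut

This section is also deterministic. We work in the identity frame with unit 1.

**Lemma 4.1.** *Fix $\xi>0$, a gauge $\beta$, constants $0<c_*<c<C_*$, and $s\in(0,1/8]$. There are $\kappa_0>0$ and a finite set $\Phi$ of smooth nonnegative functions supported in $A'$ with the following property.*

*Let $D,\tilde D$ be continuous length metrics on $\mathbb R^d$ with $c_*D\le\tilde D\le C_*D$, and let $z,w\notin B_7$. Assume that:*

* *$D$ is $\beta$-regular;*
* *there is a $(c,s)$-shortcut $\gamma$ whose endpoints satisfy $2\le|u|,|v|\le3$;*
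* *some $D$-geodesic from $z$ to $w$ meets $B_{1/4}$.*

*Then there is $f\in\Phi$ such that, with $D'=e^{-\xi f}\cdot D$ and $\tilde D'=e^{-\xi f}\cdot\tilde D$, every $D'$-geodesic from $z$ to $w$ has a segment in $B_7$ whose endpoints $p,q$ satisfy*
$$C_*D'(p,q)-\tilde D'(p,q)\ge\kappa_0 .$$

*Proof.* We make a neighbourhood of $\gamma$ cheap and attach two much cheaper thin tubes to its ends.

**Step 1: reduction by compactness.** Put $S=\partial B_4$ and $b=\beta(1/8)$. Let $t_z=D(z,S)$ and $t_w=D(w,S)$ be attained at $x,y\in S$. The given geodesic visits $B_{1/4}$ between its first and last visits to $S$. By (R1),
$$D(z,w)\ge t_z+t_w+b.\tag{4.1}$$
Thus $D(x,y)\ge b$, and (R2) gives $|x-y|\ge\beta(b)$. So $(x,y,u,v)$ lies in the fixed compact set
$$\Pi=\{x,y\in S,\ |x-y|\ge\beta(b),\ 2\le|u|,|v|\le3,\ |u-v|=s\}.$$
It suffices to construct, for each $(x_0,y_0,u_0,v_0)\in\Pi$, a function $f$ and a positive constant that work whenever $(x,y,u,v)$ lies in a neighbourhood of this point. The function, constant and neighbourhood must not depend on the metrics or on $z,w$.

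**Step 2: construction of $f$.** Since $\operatorname{diam}\gamma=s$, the path $\gamma$ lies in the convex lens $\overline B(u,s)\cap\overline B(v,s)$. Let $K_0$ be the lens of $u_0,v_0$. Both points lie on its boundary.

Choose disjoint polygonal arcs $K_1$ from $x_0$ to $u_0$ and $K_2$ from $y_0$ to $v_0$, with interiors in $\{1<|\cdot|<4\}\setminus K_0$. This is possible also for $d=2$, because $K_1$ joins two different boundary components of that domain and so does not disconnect it.

Write $K^\varepsilon$ for the closed $\varepsilon$-neighbourhood of a set $K$. Choose constants in the following order.

1. Put $\kappa=(C_*-c)\beta(s)/(8C_*)$.
2. Choose $\varepsilon\in(0,1/8)$ so that all three sets $K_i^{2\varepsilon}$ lie in $A'$, so that $K_1^{2\varepsilon}\cap K_2^{2\varepsilon}=K_0^{2\varepsilon}\cap S^{2\varepsilon}=\emptyset$, and so that for $i=1,2$,
$$\operatorname{diam}(K_i^{2\varepsilon}\cap S^{2\varepsilon})\le\beta(b/2),\qquad\operatorname{diam}(K_i^{2\varepsilon}\cap K_0^{2\varepsilon})\le\beta(\kappa).\tag{4.2}$$
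This is possible because $K_i\cap S$ and $K_i\cap K_0$ are single points.
3. Put $\theta=\beta(\varepsilon)/4\le b/4$. Choose $M>0$ so that $\mu=e^{-\xi M}$ satisfies $\mu(2\kappa+cL/c_*)\le\theta$.
4. Put $\eta=\min\{\varepsilon,\beta(\kappa\mu/3)\}$, $V_i=K_i^\eta$ and $V=V_0\cup V_1\cup V_2$.
5. By (R1) and (R2), points of $K_i$ at distance at most $\beta(\beta(\eta/2))$ are joined in $K_i^{\eta/2}$ by a path of $D$-length at most 1. So any two points of $K_i$ are joined in $K_i^{\eta/2}$ with $D$-length at most some $L'$ independent of $D$. Choose $M'>0$ with $e^{-\xi M'}L'\le\kappa\mu/3$.

Let $\chi_i$ be smooth, $[0,1]$-valued, equal to 1 on $K_i^{\eta/2}$ and supported in $V_i$. Set
$$f=M\chi_0+M'(\chi_1+\chi_2).$$
Take the neighbourhood in $\Pi$ so small that $x,u\in V_1$, $y,v\in V_2$, and the lens of $u,v$ lies in $K_0^{\eta/2}$.

By (R2), each point of $V_i$ is within $D$-distance $\kappa\mu/3$ of $K_i$. Since $D'\le D$, and since $f\ge M$ on $\gamma$,
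$$\operatorname{diam}_{D'}V_i\le\kappa\mu\quad(i=1,2),\qquad\operatorname{len}(\gamma;\tilde D')\le\mu cD(u,v).\tag{4.3}$$
We also have $c_*D'\le\tilde D'\le C_*D'$. Thus $D'(x,y)\le2\kappa\mu+\mu cL/c_*\le\theta$, and
$$D'(z,w)\le t_z+t_w+\theta.\tag{4.4}$$

**Step 3: the new geodesic visits both tubes.** Let $P'$ be a $D'$-geodesic from $z$ to $w$. By (4.1) and (4.4), it meets $V$. Let $x',y'$ be its first and last points in $V$. Let $l_z,l_w$ be the lengths of the parts before $x'$ and after $y'$. These lengths are the same for $D$ and $D'$.

Every point of $V$ is within $D$-distance $\theta$ of $\overline B_4$. Hence $l_z\ge t_z-\theta$ and $l_w\ge t_w-\theta$. By (4.4), $l_z\le t_z+2\theta$ and $l_w\le t_w+2\theta$, and the part $P''$ between $x'$ and $y'$ satisfies
$$\operatorname{len}(P'';D')\le3\theta<\beta(\varepsilon).\tag{4.5}$$
As $f=0$ outside $B_5$, (R1) and (4.5) show that $P''\subset B_7$.

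We claim that $x'\in S^\varepsilon$. If $|x'|\ge4$, this holds because $V\subset\overline B_{4+\eta}$. If $|x'|<4$, then $P'$ meets $S$ before $x'$, at a time at least $t_z$. So $D(x',S)\le2\theta<\beta(\varepsilon)$, and (R1) gives the claim. Likewise $y'\in S^\varepsilon$. In particular $x',y'\notin V_0$.

By (4.1) and (4.4),
$$D(x',y')\ge D(z,w)-l_z-l_w\ge b-\theta>b/2.$$
So $|x'-y'|>\beta(b/2)$ by (R2). By (4.2), one of $x',y'$ lies in $V_1$ and the other in $V_2$.

**Step 4: the deficit.** There is therefore a segment $\Gamma$ of $P''$ with endpoints $p\in V_1$ and $q\in V_2$ which otherwise avoids $V_1\cup V_2$. On $\Gamma$ we have $f=M\chi_0\le M$. Also $|p-q|>\varepsilon$.

Follow $\Gamma$ from $p$ until it reaches $\partial B(p,\varepsilon)$. If this piece avoided $V_0$, then $f$ would vanish on it, and (R1) would contradict (4.5). Hence $p\in K_1^{2\varepsilon}\cap K_0^{2\varepsilon}$. This set also contains $u$, so $D(p,u)\le\kappa$ by (4.2) and (R2). Similarly $D(q,v)\le\kappa$. Since $\Gamma$ is a $D'$-geodesic,
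$$D'(p,q)\ge\mu D(p,q)\ge\mu\big(D(u,v)-2\kappa\big).$$
On the other hand, (4.3) gives $\tilde D'(p,q)\le2C_*\kappa\mu+\mu cD(u,v)$. As $D(u,v)\ge\beta(s)$,
$$C_*D'(p,q)-\tilde D'(p,q)\ge\mu\big((C_*-c)\beta(s)-4C_*\kappa\big)=4C_*\kappa\mu>0 .\qquad∎$$

## 5. Proof of Theorem 1

By Weyl scaling it suffices to treat $g=h$.

### Step 1: regularity and the optimal constants

Fix a radial $\rho_0\in C_c^\infty(A)$ with $\rho_0\ge0$ and $\int\rho_0=1$. In the frame $\sigma$ we always use the unit
$$a_\sigma=r^{\xi Q}e^{\xi(h\circ\sigma,\rho_0)} .$$
Apply II and III to the field $h-(h\circ\sigma,\rho_0)$. They show that the internal metrics of $D_h^\sigma$ and $\tilde D_h^\sigma$ on $A$ are $\mathcal F_\sigma$-measurable. By III and IV, the joint law of $(D_h^\sigma,\tilde D_h^\sigma)$ does not depend on $x$. Changing $O$ only rotates this pair.

The law of $(h\circ\sigma,\rho_0)-h_r(x)$ does not depend on $\sigma$. So by V the family $(D_h^\sigma)_\sigma$ is tight, and its subsequential limits are continuous metrics. Fix $p>0$. For each $j\ge3$ there are then $\alpha_j,\delta_j>0$ such that, for every $\sigma$, with probability at least $1-p2^{-j}$ all $u,v\in\overline B_7$ satisfy
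$$|u-v|\ge2^{-j}\Rightarrow D_h^\sigma(u,v)\ge\alpha_j,\qquad|u-v|\le\delta_j\Rightarrow D_h^\sigma(u,v)<\min\{2^{-j},\alpha_3\}.$$
These events together imply regularity for the gauge that equals $\min_{3\le i\le j}\min\{\alpha_i,\delta_i,2^{-i}\}$ on $[2^{-j},2^{1-j})$. The same holds for $\tilde D$. We may thus fix a gauge $\beta$ with
$$\mathbb P[D_h\text{ and }\tilde D_h\text{ are }\beta\text{-regular in }\sigma]\ge1-p_0/2\qquad\text{for all }\sigma.\tag{5.1}$$

Since $Q>0$ and $\operatorname{Var}h_r(0)=O(\log r)$, axiom V gives $D_h(0,\partial B_r)\to\infty$ in probability as $r\to\infty$. By monotonicity this holds a.s. So closed $D_h$-balls are compact and geodesics exist. The same is true after adding any bounded continuous function to $h$.

By (5.1) and Lemmas 2.2(a) and 3.1(a), there are optimal deterministic constants $0<c_*\le C_*<\infty$ such that a.s.
$$c_*D_h\le\tilde D_h\le C_*D_h .$$
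Suppose for contradiction that $c_*<C_*$, and fix $c\in(c_*,C_*)$.

### Step 2: shortcuts have positive probability at half of all depths

Let $F_\sigma$ be the event that both metrics are $\beta$-regular in $\sigma$ and that there is a $(c,s_\beta)$-shortcut in $\sigma$. By (3.1), $F_\sigma\in\mathcal F_\sigma$. Its probability depends only on the depth of $\sigma$. Let $J$ be the set of depths at which this probability is at least $p_0/2$. We claim that
$$\liminf_{n\to\infty}\frac{|J\cap[n,2n]|}{n}\ge\frac12.\tag{5.2}$$

For depths outside $J$, let $E_\sigma$ be the event that one of the metrics is not regular or that $F_\sigma$ occurs. For depths in $J$, let $E_\sigma=\emptyset$. Then $\mathbb P[E_\sigma]\le p_0$.

If (5.2) fails, Lemma 2.2(a) shows that the frames with both metrics regular and no shortcut are a.s. abundant. Lemma 3.1(b) then gives $\tilde D_h\ge cD_h$ a.s., contrary to the optimality of $c_*$. This proves (5.2).

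### Step 3: good frames

Choose $k$ with $(1-p_0/2)^{k/2}\le p_0/2$, and distinct points $y_1,\dots,y_k\in\partial B_{5/2}$. For a frame $\sigma$ and an integer $j$, let $\sigma_i(u)=\sigma(y_i+100^{-j}u)$. Fix $j$ so large that:

* each $\sigma_i(B_7)$ lies in $\sigma(\{2<|u|<3\})$;
* the Gaussian spaces generating the $\mathcal F_{\sigma_i}$ have pairwise correlations at most $1/k$.

The second condition can be met by Lemma 2.1, and $j$ does not depend on $\sigma$.

Let $G_\sigma\in\mathcal F_\sigma$ be the event that $D_h$ is $\beta$-regular in $\sigma$ and some $F_{\sigma_i}$ occurs. If $\sigma$ has depth in $J-j$, then (5.1) and (2.2) with $p=2$ give $\mathbb P[G_\sigma]\ge1-p_0$. On $G_\sigma$, the frame $\sigma$ has a $(c,s)$-shortcut with $s=100^{-j}s_\beta$ and endpoints in $\{2\le|u|\le3\}$.

Take $\Phi,\kappa_0$ from Lemma 4.1 for this $s$, and then $T$ from Lemma 2.2(b). Put
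$$\mathcal G=\{\sigma:\ G_\sigma\text{ occurs, and }\langle h,f_\sigma\rangle\ge-T\text{ for all }f\in\Phi\}.$$
Apply Lemma 2.2(a) with $E_\sigma=G_\sigma^c$ at depths in $J-j$ and $E_\sigma=\emptyset$ elsewhere. Together with (5.2) and Lemma 2.2(b), this shows that $\mathcal G$ a.s. has density at least $\frac12-\frac18-\frac18=\frac14$.

### Step 4: the weighted count

Fix $z\ne w$ and $\delta>0$. None of the constants chosen so far depends on $z$, $w$ or $\delta$.

For $g=h$ or $g=h-f_\sigma$, put $R(g)=\tilde D_g(z,w)/D_g(z,w)$ and $\Delta^g=C_*D_g-\tilde D_g\ge0$. Define
$$Y_\sigma(g)=\mathbf 1\{R(g)>C_*-\delta\}\ \frac{\inf_P\Delta^g_P(\sigma)}{D_g(z,w)},$$
where the infimum is over $D_g$-geodesics from $z$ to $w$. This quantity is unchanged when a constant is added to $g$. Let $\Omega=\{R(h)>C_*-\delta\}$ and
$$Z_n=\int\sum_{f\in\Phi}Y_\sigma(h-f_\sigma)\,\mathbf 1\{\langle h,f_\sigma\rangle\ge-T\}\,m_n(d\sigma).$$

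*Upper bound.* By (3.4),
$$\int Y_\sigma(h)\,m_n(d\sigma)\le N\,(C_*-R(h))\,\mathbf 1_\Omega\le N\delta\,\mathbf 1_\Omega .$$
With $\Lambda=\sum_{f\in\Phi}e^{T+\|f\|^2/2}$, Tonelli's theorem and (2.1) give
$$\mathbb EZ_n\le\Lambda N\delta\,\mathbb P[\Omega].\tag{5.3}$$

*Lower bound.* Fix a realisation in $\Omega$ for which the almost sure statements above hold. Fix a $D_h$-geodesic $P$ from $z$ to $w$. For $f\in\Phi$,
$$D_{h-f_\sigma}(z,w)\le D_h(z,w),\qquad\tilde D_{h-f_\sigma}(z,w)\ge\tilde D_h(z,w)-\operatorname{diam}_{\tilde D_h}\sigma(\overline B_7).$$
The first inequality holds because $f\ge0$. The second holds because the length of a path is unchanged before its first visit and after its last visit to $\sigma(\overline B_7)$.

The diameter term tends to zero uniformly over frames of depth at least $n$ whose core meets $P$. So for large $n$, all such frames satisfy $R(h-f_\sigma)>C_*-\delta$ for every $f\in\Phi$.

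Suppose in addition that $\sigma\in\mathcal G$ and $\ell_P(\sigma)>0$. Apply Lemma 4.1 to $D_h^\sigma,\tilde D_h^\sigma$ and the points $\sigma^{-1}z,\sigma^{-1}w$. It gives $f\in\Phi$ with
$$Y_\sigma(h-f_\sigma)\ge\frac{\kappa_0a_\sigma}{D_h(z,w)}\ge\frac{\kappa_0}{L}\,\frac{\ell_P(\sigma)}{D_h(z,w)},$$
where the second inequality is (3.3). Integrating over $\mathcal G$ and using (3.2), we obtain
$$\liminf_{n\to\infty}Z_n\ge\frac{\kappa_0}{4L}\,\mathbf 1_\Omega\qquad\text{a.s.}\tag{5.4}$$

*Conclusion.* Fatou's lemma, (5.3) and (5.4) give
$$\frac{\kappa_0}{4L}\,\mathbb P[\Omega]\le\Lambda N\delta\,\mathbb P[\Omega].$$
For $\delta=\kappa_0/(8L\Lambda N)$ this forces $\mathbb P[\Omega]=0$. This $\delta$ does not depend on $z,w$. By taking rational pairs and using continuity, we get $\tilde D_h\le(C_*-\delta)D_h$ a.s. This contradicts the optimality of $C_*$. Hence $c_*=C_*$. ∎

## 6. Convergence and exact scaling

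**Proof of Theorem 2.** Let $D,\tilde D$ be two subsequential limits given by Theorem A. By Theorem 1, $\tilde D=cD$. It suffices to show that $c=1$, since then every sequence $\varepsilon\to0$ has a subsequence with the same limit in probability.

By the choice of $\mathsf a_\varepsilon$, both $1$ and $1/c$ are medians of $X=D_h(0,e_1)$. Suppose $c\ne1$, and let $I$ be the open interval between them. Then $\mathbb P[X\in I]=0$ and $\mathbb P[X\le\inf I]\ge1/2$.

Choose a smooth $f\ge0$ supported in $B_{1/2}$ and equal to 1 on $B_{1/4}$. By III, the function $t\mapsto D_{h+tf}(0,e_1)$ is continuous and tends to infinity as $t\to\infty$. So for some rational $t$ it lies in $I$ with positive probability. But the laws of $h+tf$ and $h$ are equivalent by the Cameron–Martin theorem. This is a contradiction. ∎

**Lemma 6.1.** *Let $D$ be a weak metric and $\sigma$ a fixed frame. Then a.s. $D_{h^\sigma}=\sigma^*D_h$.*

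*Proof.* By III and IV we may assume $\sigma(u)=rOu$. Define $\tilde D_g=D_{g^\sigma}(\sigma^{-1}\cdot,\sigma^{-1}\cdot)$. This map satisfies I–IV. Its rescaled metric in V at scale $\lambda$ has, up to rotation, the law of the rescaled metric of $D$ at scale $\lambda/r$. So $\tilde D$ is a weak metric, and $\tilde D=cD$ by Theorem 1.

Put $X_\lambda=\lambda^{-\xi Q}e^{-\xi h_\lambda(0)}D_h(0,\partial B_\lambda)$. We have shown that $cX_\lambda$ has the law of $X_{\lambda/r}$. Hence $c^kX_1$ has the law of $X_{r^{-k}}$ for every $k\ge1$. By V these laws are tight in $(0,\infty)$, so $c=1$. ∎

## 7. Proof of Theorem 3

We say that a metric belongs to a field if, around every point and at most small scales, the pair resembles a member of one fixed compact set of typical samples. We make this precise and show that it determines the metric.

### 7.1 Definition of the rule

Consider the Polish space $H^{-1}_{\rm loc}(A)\times C(A\times A)$, with local uniform convergence in the second factor. For a frame $\sigma$, put $k_\sigma=(h^\sigma,\rho_0)$ and
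$$X_\sigma=\big(h^\sigma|_A-k_\sigma,\ e^{-\xi k_\sigma}(\sigma|_A)^*D_h\big).$$
By Lemma 6.1 and III, the law of $X_\sigma$ does not depend on $\sigma$. By II, its second coordinate is a.s. a measurable function of its first, and $X_\sigma$ is $\mathcal F_\sigma$-measurable.

By Lusin's theorem there is a compact set $\mathcal K$ with $\mathbb P[X_\sigma\in\mathcal K]\ge1-p_0$ such that:

* for each $(g,\mathfrak d)\in\mathcal K$, we have $(g,\rho_0)=0$ and $\mathfrak d$ is a continuous length metric on $A$;
* two elements of $\mathcal K$ with the same first coordinate are equal.

From now on, $g$ is a deterministic distribution on a domain $U$, and $D$ is a deterministic continuous length metric on $U$.

Call a frame $\sigma$ **$\varepsilon$-good** for $(g,D)$ if there are a conformal map $\psi$ from a neighbourhood of $\overline B_7$ into $U$ and a continuous function $f$ on $A$ such that
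$$\|\sigma^{-1}\circ\psi-\mathrm{id}\|_{C^2(\overline B_7)}<\varepsilon,\qquad\sup f-\inf f<\varepsilon,\qquad\big(g^\psi|_A+f,\ e^{\xi f}\cdot(\psi|_A)^*D\big)\in\mathcal K.$$
The $\varepsilon$-good frames form an open set. Call $D$ **adapted** to $g$ if, for every $\varepsilon>0$, they have density at least $7/8$ in $U$.

**Lemma 7.1.** *At most one metric is adapted to a given $g$.*

*Proof.* Let $D_1,D_2$ be adapted to $g$. For each $\varepsilon$, the frames that are $\varepsilon$-good for both have density at least $3/4$, so they are abundant.

Let $\sigma$ be such a frame, with $\sigma(\overline B_7)\subset U$. Let $\psi_i,f_i$ be the witnesses, and let $(g_i,\mathfrak d_i)\in\mathcal K$ be the resulting pairs. Put $\theta_i=\sigma^{-1}\circ\psi_i$ and $k_i=\int f_i\rho_0$, so that $|f_i-k_i|<\varepsilon$. Below, $o(1)$ refers to $\varepsilon\to0$ and is uniform in the frame and the witnesses.

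*The two elements of $\mathcal K$ are close.* Fix $\rho\in C_c^\infty(A)$, and put $\rho_i=|\theta_i'|^d\,\rho\circ\theta_i$. For small $\varepsilon$, the functions $\rho_i$ are supported in a fixed compact subset of $A$ and satisfy $\int\rho_i=\int\rho$. Moreover $\rho_i\to\rho$ in $C^1$. The first coordinates of $\mathcal K$ are bounded in $H^{-1}_{\rm loc}(A)$. Therefore
$$(g^\sigma,\rho)=\big(g_i-f_i-Q\log|\theta_i'|,\ \rho_i\big)=(g_i,\rho)-k_i\int\rho+o(1).$$
Taking $\rho=\rho_0$ gives $k_1-k_2=o(1)$. It follows that $(g_1-g_2,\rho)=o(1)$ for each $\rho$.

Along any sequence $\varepsilon\to0$, joint subsequential limits of the two pairs in $\mathcal K$ thus have the same first coordinate, so they coincide. By compactness, with $A''=\{3/4\le|u|\le6\}$,
$$\sup_{A''\times A''}|\mathfrak d_1-\mathfrak d_2|=o(1).\tag{7.1}$$

*Both metrics are regular.* Use the common unit $a=e^{-\xi k_1}$. Uniformly over paths $P$ in $A$,
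$$\operatorname{len}(\theta_i\circ P;D_i^\sigma)=(1+o(1))\operatorname{len}(P;\mathfrak d_i).\tag{7.2}$$
By compactness of $\mathcal K$, there is a gauge $\beta_0$ such that every second coordinate $\mathfrak d$ satisfies, for $u,v\in A''$,
$$|u-v|\ge\delta\Rightarrow\mathfrak d(u,v)\ge\beta_0(\delta),\qquad|u-v|\le\beta_0(\delta)\Rightarrow\mathfrak d(u,v)<\delta .$$
For small $\varepsilon$, the factor in (7.2) lies in $[1/2,2]$, and $\theta_i$ is 2-bi-Lipschitz and moves points by at most $1/100$. Transporting paths by $\theta_i$ then shows that $D_1$ and $D_2$ are $\beta$-regular in $\sigma$, where
$$\beta(\delta)=\tfrac12\beta_0\big(\min\{\delta/2,\beta_0(1/8)\}\big).$$

*There is no shortcut.* Let $u,v\in A'$ with $|u-v|=s_\beta$. By (3.1), (7.2), equicontinuity and (7.1),
$$D_i^\sigma(u,v)=(1+o(1))\,\mathfrak d_i(\theta_i^{-1}u,\theta_i^{-1}v)=\mathfrak d_1(u,v)+o(1).$$
Since $\mathfrak d_1(u,v)\ge\beta_0(s_\beta)$, the ratio $D_2^\sigma(u,v)/D_1^\sigma(u,v)$ tends to 1 uniformly.

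Hence, for any $c<1$ and small enough $\varepsilon$, none of these frames has a $(c,s_\beta)$-shortcut for the pair $(D_1,D_2)$. Lemma 3.1(b) gives $D_2\ge cD_1$. Let $c\uparrow1$, and then exchange the two metrics. ∎

Let $\mathcal C$ be the class of pairs $(U,g)$ that have an adapted metric, and let $\mathbf D_{U,g}$ be that metric.

### 7.2 Verification of the three properties

**Part 1.** If $X_\sigma\in\mathcal K$, then $\sigma$ is $\varepsilon$-good for $(h,D_h)$ for every $\varepsilon$: take $\psi=\sigma$ and $f=-k_\sigma$. By Lemma 2.2(a), such frames a.s. have density at least $7/8$. So $D_h$ is a.s. adapted to $h$.

**Part 2.** Let $D$ be adapted to $g$, and let $F$ be continuous on $U$. Suppose $(\psi,f)$ witnesses that $\sigma$ is $\varepsilon$-good for $(g,D)$. Then $(\psi,f-F\circ\psi)$ produces the same element of $\mathcal K$ from the pair $(g+F,e^{\xi F}\cdot D)$.

For frames whose core meets a fixed compact set, the oscillation of $F\circ\psi$ tends to zero uniformly as the depth grows. So all sufficiently deep such frames are $2\varepsilon$-good for the new pair. Thus $e^{\xi F}\cdot D$ is adapted to $g+F$.

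**Part 3.** Let $D$ be adapted to $g$, let $\phi:V\to U$ be conformal, and let $K\subset V$ be compact. To a frame $\sigma(u)=x+rOu$ with $x\in V$, associate the tangent frame
$$\sigma'(u)=\phi(x)+r\,\nabla\phi(x)\,Ou .$$
For frames whose core meets $K$, the map $\sigma^{-1}\circ\phi^{-1}\circ\sigma'$ tends uniformly to the identity in $C^2(\overline B_8)$ as the depth grows.

Let $\varepsilon<1$, and suppose $(\psi,f)$ witnesses that $\sigma'$ is $\varepsilon$-good for $(g,D)$. Then $(\phi^{-1}\circ\psi,f)$ produces the same element of $\mathcal K$ from the pair $(g^\phi,\phi^*D)$. Also
$$\sigma^{-1}\circ\phi^{-1}\circ\psi=(\sigma^{-1}\circ\phi^{-1}\circ\sigma')\circ(\sigma'^{-1}\circ\psi).$$
So $\sigma$ is $2\varepsilon$-good for $(g^\phi,\phi^*D)$ once it is deep enough.

It remains to compare densities. The map $\sigma\mapsto\sigma'$ is injective. It preserves the measure $r^{-d}\,dx\,dt\,dO$, because the Jacobian $|\phi'(x)|^d$ cancels the change in $r^{-d}$. Near $K$ it changes depths by a bounded amount. It also changes the condition $|x-y|<r/4$ into $|\phi(x)-\phi(y)|<(1+o(1))r'/4$, where $r'=|\phi'(x)|r$.

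Hence the image of $\nu_{y,n}$ is within total variation distance $o(1)$ of $\nu_{\phi(y),n}$, uniformly in $y\in K$. The $2\varepsilon$-good frames for $(g^\phi,\phi^*D)$ therefore have density at least $7/8$ in $V$. Thus $\phi^*D$ is adapted to $g^\phi$. ∎
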